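\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem{result}{Theorem}
\newtheorem{propositionresult}[result]{Proposition}
\renewcommand{\theresult}{\Alph{result}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Codimension two \& positive curvature]{Totally geodesic submanifolds of codimension two in positive sectional curvature}
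\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wilking proved that a closed, simply connected, positively curved manifold of odd dimension is a homotopy sphere if it has a totally geodesic submanifold of codimension two.
In even dimensions, the problem is whether such a manifold must be a homotopy sphere or a homotopy complex projective space.
We give a counterexample in dimension four: a positively curved metric on $S^2\times S^2$ for which the diagonal is totally geodesic.
The interchange of the two factors is an isometry of this metric, and the metric can be taken arbitrarily close to a round product.
\end{abstract}

\maketitle

\section{Introduction}

A totally geodesic submanifold of small codimension sees much of the topology of a positively curved manifold.
This principle goes back to Frankel \cite{Frankel}.
Its strongest form is Wilking's connectedness lemma \cite[Theorem 2.1]{Wilking}: if $M^n$ is closed and has positive sectional curvature, then the inclusion of a closed, embedded, totally geodesic submanifold $N^{n-d}$ is $(n-2d+1)$-connected.
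Since fixed point sets of isometries are totally geodesic, the lemma underlies most classification results for positively curved manifolds with large symmetry.

Suppose $M^n$ is simply connected and $d=2$.
Wilking combined his lemma with Poincar\'e duality to show that $M^n$ is a homotopy sphere when $n$ is odd.
When $n$ is even, the same argument shows that the cohomology vanishes in odd degrees, and that multiplication by the class dual to $N$ gives isomorphisms
\[
H^2(M;\mathbb{Z})\cong H^4(M;\mathbb{Z})\cong\dots\cong H^{n-2}(M;\mathbb{Z}).
\]
So $M^n$ is homotopy equivalent to $S^n$ or $\CP^{n/2}$ as soon as $b_2(M)\leq 1$, but the argument does not bound $b_2(M)$.
This leaves the following problem:

\begin{question}
Let $M^n$ be a closed, simply connected, positively curved manifold of even dimension $n\geq4$, and suppose it contains a closed, embedded, totally geodesic submanifold $N$ of codimension two.
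Is $M^n$ homotopy equivalent to $S^n$ or $\CP^{n/2}$?
\end{question}

Grove and Searle proved that the answer is yes, even up to diffeomorphism, when $N$ is fixed by an isometric circle action \cite{GroveSearle}.
In dimension four, Hsiang and Kleiner showed that any nontrivial isometric circle action suffices \cite{HsiangKleiner}.
Our main result is that the answer in general is no, and that the circle in the Grove--Searle theorem cannot be replaced by $\mathbb{Z}_2$:

\begin{result}\label{result:main}
There is a closed, simply connected $4$-manifold with positive sectional curvature and $b_2=2$ that contains an embedded, totally geodesic $2$-sphere.
This sphere is the fixed point set of an isometric involution.
\end{result}

We do not decide the Question in even dimensions $n\geq6$.
Theorem \ref{result:main} is an immediate consequence of the next statement, in which the fixed point set of $\sigma$ is the diagonal.

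\begin{result}\label{result:swap}
The manifold $S^2\times S^2$ has metrics of positive sectional curvature that are invariant under the involution $\sigma(p_1,p_2)=(p_2,p_1)$.
Such metrics exist in every $C^\infty$-neighborhood of the product of two round spheres of equal radius.
\end{result}

The first positively curved metric on $S^2\times S^2$ was found recently by Brendle and Hung \cite{BrendleHung}.
They perturb, to third order, the non-negatively curved metric of Cheeger \cite{Cheeger} and M\"uter \cite{Mueter}.
Fang and Wu then gave a construction of second order; we know it through the account of Liu and Xu \cite[Sections 1.3 and 3]{LiuXu}.
Positively curved metrics for which a projection is a Riemannian submersion were constructed by Cavenaghi, Georgiev, and Speran\c{c}a \cite{CGS} and by Li and Petersen \cite{LiPetersen}.
To our knowledge, none of these metrics has been shown to contain a totally geodesic surface.
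Positive curvature is an open condition and being totally geodesic is not, so Theorem \ref{result:swap} cannot be read off from these existence results.

Our proof is self-contained, but it takes two ideas from this work.
From Brendle and Hung we take the overall scheme: start with the Cheeger--M\"uter metric, and expand the minimum of the curvature near its planes of zero curvature.
Each such plane is tangent to a product of two great circles with a common axis $\nu\in S^2$.
From Fang and Wu we take the idea of changing the inertia tensor of the acting rotation group.
The axis then moves along each flat, and curvature can be carried to axes on which a fixed height function vanishes.

What we add is a $\sigma$-invariant source of positive curvature:

\begin{propositionresult}\label{result:bend}
Let $H:\R^3\to\R$ be linear.
Every Cheeger--M\"uter metric with sufficiently small deformation parameter has a $\sigma$-invariant variation with the following property.
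At each plane of zero curvature, with axis $\nu$, the first variation of the sectional curvature vanishes, and its second order coefficient, minimized over nearby planes, is at least $\frac12H(\nu)^2$.
\end{propositionresult}

To prove this, we bend the flat tori so that their second fundamental forms satisfy the Codazzi equation to first order.
This amounts to a linear system of two ordinary differential equations.
The minimization over nearby planes then costs nothing, and the Gauss equation gives the result.
In particular, we never need to compute the curvature tensor of the background metric.

\subsection{Organization}
Section \ref{sec:examples} collects examples.
In Section \ref{sec:background}, we describe the background metrics and their flats.
In Section \ref{sec:variation}, we give a second order criterion for positive curvature.
We prove Proposition \ref{result:bend} in Section \ref{sec:bend}, and Theorems \ref{result:main} and \ref{result:swap} in Section \ref{sec:proof}.

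\section{Examples}\label{sec:examples}

\begin{example}
The standard totally geodesic submanifolds of codimension two are $S^{n-2}\subset S^n$ and $\CP^{m-1}\subset\CP^m$.
Both are fixed by circle actions.
The real projective plane in $\CP^2$ is fixed by an involution, but not by a circle.
In all of these examples, the ambient manifold has $b_2\leq1$.
\end{example}

\begin{example}
In the product of two equal round spheres, the diagonal is the fixed point set of $\sigma$, and the antidiagonal is the fixed point set of $(p_1,p_2)\mapsto(-p_2,-p_1)$.
Both maps are isometries of all the background metrics of Section \ref{sec:background}.
The two surfaces are disjoint, so by Frankel's theorem they cannot both be totally geodesic in a positively curved metric.
Theorem \ref{result:swap} shows that it is enough to give up one of them.
\end{example}

\section{The background metrics}\label{sec:background}

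In this section, we define a family of non-negatively curved metrics on $M=S^2\times S^2\subset\R^3\times\R^3$ and determine their planes of zero curvature.

\begin{definition}
The \textit{momenta} of a covector $\xi$ at $(p_1,p_2)\in M$ are the vectors $\mu_1\perp p_1$ and $\mu_2\perp p_2$ such that
\[
\xi(\omega_1\times p_1,\omega_2\times p_2)=\langle\omega_1,\mu_1\rangle+\langle\omega_2,\mu_2\rangle\qquad\text{for all }\omega_1,\omega_2\in\R^3.
\]
We write $\xi=(\mu_1,\mu_2)$ and $\mu=\mu_1+\mu_2$.
\end{definition}

For a positive definite symmetric $3\times3$ matrix $\Lambda$, let $g_\Lambda$ be the metric on $M$ whose dual norm is
\begin{equation}\label{eq:cometric}
|\xi|^2=2|\mu_1|^2+2|\mu_2|^2+\langle\Lambda\mu,\mu\rangle.
\end{equation}
It is $\sigma$-invariant, since $\sigma$ interchanges $\mu_1$ and $\mu_2$.
As $\Lambda\to0$, it tends to the product of two spheres of radius $1/\sqrt2$.
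The Cheeger--M\"uter metrics are those with $\Lambda=\tau I$.
We use $g_\Lambda$ to identify vectors with covectors.
Thus tangent vectors have momenta, and a quadratic expression in $\mu_1,\mu_2$ defines a symmetric $2$-tensor on $M$ that depends smoothly on $\Lambda$.

Give each sphere half of the unit round metric.
Give $\SO(3)$ the left-invariant metric equal to $\langle\Lambda^{-1}\omega,\omega\rangle$ on $\mathfrak{so}(3)=\R^3$.
The diagonal left action of $\SO(3)$ on $S^2\times S^2\times\SO(3)$ is free and isometric, with orbit map
\[
\pi(p_1,p_2,A)=(A^{-1}p_1,A^{-1}p_2).
\]
At $A=I$, the vector dual to $\pi^*\xi$ is
\begin{equation}\label{eq:lift}
(2\mu_1\times p_1,\;2\mu_2\times p_2,\;-\Lambda\mu).
\end{equation}
Its squared length is \eqref{eq:cometric}.
Hence $\pi$ is a Riemannian submersion onto $(M,g_\Lambda)$, and \eqref{eq:lift} is the horizontal lift of $\xi$.

Let $\cG$ be the bundle of $2$-planes in $T^*M$.
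Let $\cZ\subset\cG$ consist of the planes spanned by $(\nu,0)$ and $(0,\nu)$, where $\nu$ is a unit vector orthogonal to $p_1$ and $p_2$.
We call $\nu$, which is determined up to sign, the \textit{axis} of the plane.
Note that $\cZ$ does not depend on $\Lambda$.

\begin{lemma}\label{lem:flats}
Let $P\in\cZ$ have axis $\nu$.
There is a totally geodesic immersion $\R^2\to(M,g_\Lambda)$, tangent to $P$ at the origin, whose coordinate fields $X=\partial/\partial t_1$ and $Y=\partial/\partial t_2$ have momenta
\[
X=\tfrac12\big(-\nu(t_2),\nu(t_2)\big),\qquad Y=\tfrac12\big(\nu(t_2),\nu(t_2)\big).
\]
Here $\nu(t)$ solves $\nu'=\Lambda\nu\times\nu$ with $\nu(0)=\nu$.
The induced metric is the flat metric $dt_1^2+(1+\langle\Lambda\nu,\nu\rangle)\,dt_2^2$.
\end{lemma}

\begin{proof}
Let $R(t)$ be the rotation about $\nu$ through the angle $t$.
Let $A(t)$ be the geodesic of $\SO(3)$ that starts at $I$ with velocity $-\Lambda\nu$, and let $\omega=A^{-1}A'$.
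By conservation of angular momentum, $A\Lambda^{-1}\omega=-\nu$ for all $t$.
So $\nu(t):=A(t)^{-1}\nu$ satisfies $\omega(t)=-\Lambda\nu(t)$ and $\nu'=-\omega\times\nu=\Lambda\nu\times\nu$.

The map
\[
\Phi(t_1,t_2)=\big(R(t_2-t_1)p_1,\;R(t_2+t_1)p_2,\;A(t_2)\big)
\]
parametrizes an affine plane in a product of three geodesics.
It is therefore totally geodesic, with constant induced metric.
After translation by $A(t_2)^{-1}$, its coordinate fields take the form \eqref{eq:lift} with the stated momenta.
So $\Phi$ is horizontal, and $\pi\circ\Phi$ is the required immersion.
\end{proof}

\begin{lemma}\label{lem:zeroset}
Let $\tau>0$, and let $\Lambda$ be sufficiently close to $\tau I$.
Then the sectional curvature of $g_\Lambda$, as a function on $\cG$, is non-negative and has zero set $\cZ$.
Moreover, $\cZ$ is a compact submanifold, and the Hessian of the sectional curvature is positive definite on any complement of $T\cZ$.
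\end{lemma}

\begin{proof}
For $\Lambda$ near $\tau I$, the metric on $\SO(3)$ is positively curved.
By O'Neill's formula and \eqref{eq:lift}, the unnormalized curvature of the pair $(\mu_1,\mu_2)$, $(\bar\mu_1,\bar\mu_2)$ is at least a positive constant times
\begin{equation}\label{eq:oneill}
|\mu_1\times\bar\mu_1|^2+|\mu_2\times\bar\mu_2|^2+|\mu\times\bar\mu|^2.
\end{equation}
If the first two terms vanish on a plane, then both of its projections have rank one.
The plane is then spanned by covectors $(\nu_1,0)$ and $(0,\nu_2)$.
The third term vanishes only if $\nu_1$ and $\nu_2$ are parallel.
So the zero set is contained in $\cZ$, and it equals $\cZ$ by Lemma \ref{lem:flats}.

Near a plane of $\cZ$ with axis $\nu$, parametrize $\cG$ by the spans of
\[
(\nu_1,\;\varepsilon_2\,p_2\times\nu_2)\qquad\text{and}\qquad(\varepsilon_1\,p_1\times\nu_1,\;\nu_2),
\]
where $\nu_i\perp p_i$ is a unit vector near $\nu$ and $\varepsilon_i$ is near $0$.
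The map $(\varepsilon_1,\varepsilon_2,\nu_1,\nu_2)$ is a submersion to $\R^2\times S^2\times S^2$.
The set $\cZ$ is given by $\varepsilon_1=\varepsilon_2=0$ and $\nu_1=\nu_2$, so it is a submanifold.
The three cross products in \eqref{eq:oneill} have lengths $|\varepsilon_1|$, $|\varepsilon_2|$, and $|\nu_1\times\nu_2|+O(|\varepsilon_1|+|\varepsilon_2|)$.
Hence \eqref{eq:oneill} is at least a positive constant times $\varepsilon_1^2+\varepsilon_2^2+|\nu_1-\nu_2|^2$, which proves the last claim.
\end{proof}

\section{Second variation of the curvature}\label{sec:variation}

In this section, we record the test for positive curvature that we will use; compare \cite[Section 2]{BrendleHung} and \cite[Lemma 1.3]{LiuXu}.
Fix $\Lambda$ as in Lemma \ref{lem:zeroset}.
For symmetric $2$-tensors $h$ and $k$, set
\[
g_s=g_\Lambda+sh+s^2k.
\]
Let $K(P,s)$ be the sectional curvature of $P\in\cG$ with respect to $g_s$, where $P$ is regarded as a tangent plane by means of the fixed metric $g_\Lambda$.

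The flats of Lemma \ref{lem:flats} have second fundamental form $O(s)$ with respect to $g_s$.
By the Gauss equation, $\partial_sK(P,0)$ for $P\in\cZ$ is the first variation of their intrinsic curvature.
This is
\begin{equation}\label{eq:first}
\cL(h)=\frac{XY\,h(X,Y)-\frac12XX\,h(Y,Y)-\frac12YY\,h(X,X)}{|X|^2|Y|^2}.
\end{equation}

Now assume that $h$ restricts to zero on every plane of $\cZ$.
Then $\cL(h)=0$, so $K$ and $dK$ vanish along $\cZ\times\{0\}$.
It follows that $\Hess K$ is well defined there and has $T\cZ\times\{0\}$ in its kernel.

\begin{definition}
For $P\in\cZ$, the \textit{minimized second order coefficient} is
\[
\cQ(h,k)(P)=\min_{v\in T_P\cG}\tfrac12\Hess K\big((v,1),(v,1)\big).
\]
\end{definition}

\begin{lemma}\label{lem:criterion}
The minimum exists, and the following hold:
\begin{enumerate}
\item If $h$ and $k$ depend smoothly on $\Lambda$, then $\cQ(h,k)(P)$ is continuous in $(P,\Lambda)$.
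\item $\cQ(h,k+\bar k)=\cQ(h,k)+\cL(\bar k)$ for every symmetric $2$-tensor $\bar k$.
\item If $\cQ(h,k)>0$ on $\cZ$, then $g_s$ is positively curved for all small $s\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may restrict $v$ to a fixed smooth complement of $T\cZ$.
The Hessian is positive definite on this complement by Lemma \ref{lem:zeroset}.
So the minimum exists and is a Schur complement, which gives Part (1).
Adding $s^2\bar k$ to $g_s$ changes only the $\partial_s^2$ entry of the Hessian, and it changes that entry by $2\cL(\bar k)$.
This gives Part (2).

If $\cQ(h,k)>0$, then $\Hess K$ is positive definite transverse to the compact submanifold $\cZ\times\{0\}$ of $\cG\times\R$.
By Taylor's theorem, $K>0$ on a neighborhood of this submanifold, except on the submanifold itself.
Away from a neighborhood of $\cZ$, the function $K(\cdot,0)$ has a positive lower bound.
Part (3) follows.
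\end{proof}

\section{Bending the flat tori}\label{sec:bend}

In this section, we prove Proposition \ref{result:bend}.
Let $2\theta\in[0,\pi]$ be the angle between $p_1$ and $p_2$.
Let $\cE$ be the ring of functions $\phi(\sin^2\theta)$, where $\phi$ is smooth on $[0,1]$.
Since $\sin^2\theta=\frac14|p_1-p_2|^2$, these are smooth, $\sigma$-invariant functions on $M$.

Fix a linear function $H$ on $\R^3$.
For $\alpha,\beta,\chi\in\cE$, define symmetric $2$-tensors by their quadratic forms:
\begin{equation}\label{eq:hk}
\begin{aligned}
h&=\alpha\,H(\mu_2-\mu_1)\,\langle p_2-p_1,\mu\rangle+\beta\,H(\mu)\,\langle p_1+p_2,\mu\rangle,\\
k&=\chi\,H(\mu)^2.
\end{aligned}
\end{equation}
For every $\Lambda$, both tensors are smooth on $M$ and $\sigma$-invariant.
Also, $h$ vanishes on each plane of $\cZ$, because there $\mu$ is orthogonal to $p_1$ and $p_2$.
The following is the precise form of Proposition \ref{result:bend}:

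\begin{proposition}\label{prop:bend}
Let $\Lambda=\tau I$, where $\tau>0$ is sufficiently small.
Then there exist $\alpha,\beta,\chi\in\cE$ such that $\cQ(h,k)\geq\frac12H(\nu)^2$ on $\cZ$.
\end{proposition}

\subsection{Adapted tensors}

Write $g=g_{\tau I}$, and let $M^\circ\subset M$ be the set where $0<\theta<\pi/2$.
As in \cite[Section 3]{BrendleHung}, we identify $M^\circ$ with $(0,\pi/2)\times\SO(3)$ by writing
\[
p_1=\cos\theta\,q_1-\sin\theta\,q_2,\qquad p_2=\cos\theta\,q_1+\sin\theta\,q_2
\]
for an oriented orthonormal frame $(q_1,q_2,q_3)$.
Let $E_i$ be the vector field that rotates the frame about $q_i$, so that $E_iq_j=q_i\times q_j$.
These fields commute with $\partial_\theta$, and $[E_1,E_2]=E_3$ together with its cyclic permutations.
Every covector satisfies
\begin{equation}\label{eq:components}
\xi(E_i)=\langle\mu,q_i\rangle,\qquad\xi(\partial_\theta)=\langle\mu_2-\mu_1,q_3\rangle.
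\end{equation}
For $\tau=0$, the fields $\partial_\theta,E_1,E_2,E_3$ are orthogonal and have lengths $1,\sin\theta,\cos\theta,1$.
By \eqref{eq:cometric} and \eqref{eq:components}, they are also $g$-orthogonal, with $|\partial_\theta|=1$ and $|E_i|=f_i$, where
\[
f_1=\frac{\sin\theta}{\sqrt{1+\tau\sin^2\theta}},\qquad
f_2=\frac{\cos\theta}{\sqrt{1+\tau\cos^2\theta}},\qquad
f_3=\frac1{\sqrt{1+\tau}}.
\]
Put $e_i=E_i/f_i$.

Over $M^\circ$, the set $\cZ$ is the plane field $\cD=\operatorname{span}\{\partial_\theta,E_3\}$, with axis $q_3$.
In Lemma \ref{lem:flats}, we have $X=\partial_\theta$ and $Y=(1+\tau)E_3$.
For the rest of this section, we abbreviate the function $H(q_3)$ to $H$.
It is constant on the leaves of $\cD$.

The normal fields $e_1,e_2$ are parallel along $\partial_\theta$.
The Koszul formula gives $\nabla_{e_3}e_1=me_2$ and $\nabla_{e_3}e_2=-me_1$, where
\begin{equation}\label{eq:m}
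m=\frac{f_1^2+f_2^2-f_3^2}{2f_1f_2f_3}
=\frac{\tau(2+\tau)\sin\theta\cos\theta}{2\sqrt{(1+\tau)(1+\tau\sin^2\theta)(1+\tau\cos^2\theta)}}.
\end{equation}

\begin{definition}
A symmetric $2$-tensor $\hat h$ on $M^\circ$ is \textit{adapted}, with \textit{coefficients} $(u(\theta),w(\theta))$, if it vanishes on $\cD\times\cD$ and
\[
\hat h(\partial_\theta,E_2)=Hu,\qquad \hat h(E_3,E_1)=Hw,\qquad \hat h(\partial_\theta,E_1)=\hat h(E_3,E_2)=0.
\]
No condition is placed on $\hat h(E_i,E_j)$ for $i,j\in\{1,2\}$.
\end{definition}

The momenta of vectors in $\cD$ are multiples of $q_3$.
So \eqref{eq:components} shows that the tensor $h$ in \eqref{eq:hk} is adapted, with
\begin{equation}\label{eq:uw}
u=\alpha f_2^2\sin\theta,\qquad w=\beta f_1^2f_3^2\cos\theta.
\end{equation}

The definition of $\cQ$ is local, so it also applies to variations of $g$ that are defined only on $M^\circ$.
Primes will denote derivatives in $\theta$.

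\begin{lemma}\label{lem:gauss}
Let $\hat h$ be adapted with coefficients $(u,w)$, and set
\begin{equation}\label{eq:abc}
a=\frac{u'}{f_2},\qquad b=\frac{w'-u}{2f_1f_3},\qquad c=\frac{w}{f_2f_3^2}.
\end{equation}
Suppose that
\begin{equation}\label{eq:codazzi}
b'=-ma,\qquad c'=mb.
\end{equation}
Then for every symmetric $2$-tensor $\hat k$, we have $\cQ(\hat h,\hat k)=H^2(b^2-ac)+\cL(\hat k)$ over $M^\circ$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a leaf of $\cD$, and write its second fundamental form with respect to $g+s\hat h+s^2\hat k$ as $sB+O(s^2)$.
Let $U_1,U_2\in\{\partial_\theta,E_3\}$ and $E\in\{E_1,E_2\}$.
We have $\nabla_{U_1}U_2=0$ at $s=0$, and $\hat h(U_1,U_2)$ vanishes identically.
Differentiating the Koszul formula in $s$ therefore gives
\[
2g(B(U_1,U_2),E)=U_1\hat h(U_2,E)+U_2\hat h(U_1,E)-\hat h([U_1,E],U_2)-\hat h([U_2,E],U_1).
\]
Evaluating the right side, we obtain
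\[
B(\partial_\theta,\partial_\theta)=Ha\,e_2,\qquad B(\partial_\theta,e_3)=Hb\,e_1,\qquad B(e_3,e_3)=Hc\,e_2.
\]
It follows that
\begin{align*}
(\nabla_{\partial_\theta}B)(e_3,\partial_\theta)-(\nabla_{e_3}B)(\partial_\theta,\partial_\theta)&=H(b'+ma)\,e_1,\\
(\nabla_{\partial_\theta}B)(e_3,e_3)-(\nabla_{e_3}B)(\partial_\theta,e_3)&=H(c'-mb)\,e_2,
\end{align*}
and both expressions vanish by \eqref{eq:codazzi}.

Let $P=T_x\Sigma$.
The derivative of $K(\cdot,s)$ at $P$, along the fiber of $\cG$ over $x$, is a linear combination of curvature components with three entries tangent to $\Sigma$ and one entry normal to it.
By the Codazzi equation and the preceding computation, these components are $O(s^2)$.
So $\Hess K((v,0),(0,1))=0$ whenever $v$ is tangent to the fiber.
The same holds for $v\in T_P\cZ$.
Since $\cZ$ is a section of $\cG$ over $M^\circ$, these two spaces span $T_P\cG$.
The minimum defining $\cQ$ is therefore attained at $v=0$.

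Finally, the metric induced on $\Sigma$ is the restriction of $g+s^2\hat k$.
The Gauss equation gives
\[
K(P,s)=s^2\big(\cL(\hat k)+H^2(b^2-ac)\big)+O(s^3).\qedhere
\]
\end{proof}

\subsection{Solving the Codazzi equation}

We will use repeatedly that differentiation interchanges the modules $\sin\theta\,\cE$ and $\cos\theta\,\cE$.

\begin{lemma}\label{lem:ode}
For small $\tau>0$, there are $u_*\in\sin\theta\,\cE$ and $w_*\in\cos\theta\,\cE$ whose associated functions \eqref{eq:abc} satisfy \eqref{eq:codazzi} and $b^2-ac\geq\frac12$.
\end{lemma}

\begin{proof}
Put $r=f_2f_3^2m-2f_1f_3\in\sin\theta\,\cE$, and consider the relation
\begin{equation}\label{eq:constraint}
(f_2+rm)\,a=(f_3^2f_2'm+r')\,b+f_3^2f_2''\,c.
\end{equation}
Its three coefficients lie in $\cos\theta\,\cE$ and depend smoothly on $\tau\geq0$.
At $\tau=0$, division by $\cos\theta$ turns it into $a=-2b-c$.
So for small $\tau$, the relation is equivalent to $a=\gamma_1b+\gamma_2c$, where $\gamma_1,\gamma_2\in\cE$ tend uniformly to $-2$ and $-1$ as $\tau\to0$.

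Substitute this into \eqref{eq:codazzi}, and use the variable $\sin^2\theta$.
By \eqref{eq:m}, we obtain a linear system for $(b,c)$ whose coefficients are smooth on $[0,1]$ and of size $O(\tau)$.
Solve it with $b=0$ and $c=1$ at $\theta=0$.
Then $a,b,c\in\cE$, and $(a,b,c)\to(-1,0,1)$ uniformly as $\tau\to0$.
In particular, $b^2-ac\geq\frac12$ for small $\tau$.

Now define
\[
w_*=f_2f_3^2c,\qquad u_*=w_*'-2f_1f_3b=f_3^2f_2'c+rb.
\]
These functions lie in the required modules, and the last two equations of \eqref{eq:abc} hold.
By \eqref{eq:codazzi} and \eqref{eq:constraint},
\[
u_*'=f_3^2f_2''c+(f_3^2f_2'm+r')b-rma=f_2a,
\]
which is the first equation of \eqref{eq:abc}.
\end{proof}

\subsection{Extension across the diagonal and the antidiagonal}

The pair $(u_*,w_*)$ is not of the form \eqref{eq:uw}, because $u_*(\pi/2)$ and $w_*(0)$ are not zero.
We correct this with a family of diffeomorphisms of $M^\circ$.

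\begin{proof}[Proof of Proposition \ref{prop:bend}]
Let $u_*,w_*$ be as in Lemma \ref{lem:ode}.
On $M^\circ$, define
\[
\psi=\frac{(1+\tau)\,w_*(0)\cos^2\theta+u_*(\pi/2)\sin^2\theta}{\cos\theta},\qquad V=H\psi E_2.
\]
We have
\begin{equation}\label{eq:brackets}
[V,\partial_\theta]=-H\psi'E_2,\qquad[V,E_3]=H\psi E_1.
\end{equation}
Also, $[V,E_1]+H\psi E_3$ and $[V,E_2]$ are multiples of $E_2$.
It follows that the Lie derivative $\Lie_Vg$ is adapted, with coefficients
\[
f_2^2\psi'\in\sin\theta\,\cE,\qquad
(f_3^2-f_1^2)\psi=\frac{\psi\cos^2\theta}{(1+\tau)(1+\tau\sin^2\theta)}\in\cos\theta\,\cE.
\]
The first coefficient equals $u_*(\pi/2)$ at $\theta=\pi/2$, and the second equals $w_*(0)$ at $\theta=0$.
Hence
\[
u:=u_*-f_2^2\psi'\in\sin\theta\cos^2\theta\,\cE,\qquad
w:=w_*-(f_3^2-f_1^2)\psi\in\cos\theta\sin^2\theta\,\cE.
\]
So \eqref{eq:uw} determines functions $\alpha,\beta\in\cE$.
Since $w+w_*\in\cos\theta\,\cE$, the function
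\[
\chi=f_3^{-4}\,\psi\,(w+w_*)
\]
also lies in $\cE$.
Let $h$ and $k$ be the corresponding tensors \eqref{eq:hk}, which are smooth on all of $M$.

The field $V$ is tangent to the compact level sets of $\theta$, so it has a flow $\varphi_s$ on $M^\circ$.
We have
\[
\varphi_s^*(g+sh+s^2k)=g+sh_*+s^2k_*+O(s^3),
\]
where
\[
h_*=h+\Lie_Vg,\qquad k_*=k+\tfrac12\Lie_V(h+h_*).
\]
The curvature functions of the two families differ by composition with the map $(P,s)\mapsto(d\varphi_s(P),s)$.
At $s=0$, the differential of this map sends $(v,1)$ to $(v+v_0,1)$ for a vector $v_0$ independent of $v$.
Therefore $\cQ(h,k)=\cQ(h_*,k_*)$ over $M^\circ$.

By construction, $h_*$ is adapted with coefficients $(u_*,w_*)$.
From \eqref{eq:components} and \eqref{eq:brackets}, we find
\begin{align*}
k_*(\partial_\theta,\partial_\theta)&=H^2\psi'(u+u_*),\\
k_*(\partial_\theta,E_3)&=0,\\
k_*(E_3,E_3)&=H^2\chi f_3^4-H^2\psi(w+w_*)=0.
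\end{align*}
The first of these is constant along $E_3$, so \eqref{eq:first} gives $\cL(k_*)=0$.
By Lemmas \ref{lem:gauss} and \ref{lem:ode},
\[
\cQ(h,k)=H^2(b^2-ac)\geq\tfrac12H^2
\]
over $M^\circ$.
The planes over $M^\circ$ are dense in $\cZ$, and $\cQ(h,k)$ is continuous on $\cZ$.
Hence the inequality holds on all of $\cZ$.
\end{proof}

\section{Positive curvature with a totally geodesic diagonal}\label{sec:proof}

In this final section, we prove Theorems \ref{result:main} and \ref{result:swap}.
It remains to treat the axes with $H(\nu)=0$.
Following Fang and Wu, we do this by making $\Lambda$ slightly anisotropic.
In coordinates $(x,y,z)$ on $\R^3$, we make the same choices as \cite[Section 3]{LiuXu}:
\[
D=\operatorname{diag}(-1,0,1),\qquad W(\nu)=D\nu\times\nu=(-yz,2xz,-xy),\qquad H=x+y+z.
\]
The vector field $W$ is tangent to $S^2$, and we let it act on functions by differentiation.

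\begin{lemma}\label{lem:euler}
There is a quadratic form $\Psi$ on $\R^3$ such that $WW\Psi>0$ on the great circle $S^2\cap\{H=0\}$.
\end{lemma}

\begin{proof}
We compute
\[
WH=2xz-y(x+z),\qquad WWH=(x+z)(y^2-2xz)-2y(x^2+z^2).
\]
Consider a point of $S^2$ where $H=WH=0$.
There $x+z=-y$ and $2xz=-y^2$, so $x^2+z^2=2y^2$.
It follows that $y\neq0$ and $WWH=-6y^3$.
Hence $WW(-yH)=6y^4>0$ at every such point.

Now set $\Psi=CH^2-yH$.
On the great circle,
\[
WW\Psi=2C(WH)^2+WW(-yH).
\]
By compactness, this is positive once the constant $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result:swap}]
Fix a small $\tau>0$, and take $\alpha,\beta,\chi$ from Proposition \ref{prop:bend}.
By Lemma \ref{lem:euler}, $WW\Psi$ is positive near the zero set of $H$ in $S^2$.
So we may fix $\delta>0$ such that
\begin{equation}\label{eq:margin}
\frac12H^2+\frac{\delta\,WW\Psi}{2(1+\tau)}>0\qquad\text{on }S^2.
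\end{equation}

For small $\rho\geq0$, let $\Lambda=\tau I+\rho D$.
Let $h_\rho$ and $k_\rho$ be the tensors \eqref{eq:hk}, formed with the same $\alpha,\beta,\chi$ and with the momenta of $g_\Lambda$.
Let $j_\rho$ be the tensor with quadratic form $-\Psi(\mu_2-\mu_1)$.
It is $\sigma$-invariant because $\Psi$ is even.

On a flat from Lemma \ref{lem:flats}, we have
\[
j_\rho(X,X)=-\Psi(\nu(t_2)),\qquad j_\rho(X,Y)=j_\rho(Y,Y)=0,\qquad \nu'=\rho W(\nu).
\]
For $\rho>0$, Equation \eqref{eq:first} and Part (2) of Lemma \ref{lem:criterion} therefore give
\begin{equation}\label{eq:total}
\cQ\big(h_\rho,\;k_\rho+\delta\rho^{-2}j_\rho\big)=\cQ(h_\rho,k_\rho)+\frac{\delta\,(WW\Psi)(\nu)}{2(1+\langle\Lambda\nu,\nu\rangle)}.
\end{equation}
By Part (1) of Lemma \ref{lem:criterion}, the right side converges uniformly on $\cZ$ as $\rho\to0$.
By Proposition \ref{prop:bend}, the limit is bounded below by the function in \eqref{eq:margin}.
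So \eqref{eq:total} is positive on $\cZ$ for all sufficiently small $\rho>0$.

Fix such a $\rho$.
By Part (3) of Lemma \ref{lem:criterion}, the metric
\[
g_\Lambda+s\,h_\rho+s^2\big(k_\rho+\delta\rho^{-2}j_\rho\big)
\]
has positive sectional curvature for all small $s\neq0$.
Each of its terms is $\sigma$-invariant.
Choosing $\tau$, then $\rho$, and then $s$ small makes it as close as we like, in the $C^\infty$ topology, to the product of two spheres of radius $1/\sqrt2$.
Other radii are obtained by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result:main}]
Give $S^2\times S^2$ a metric from Theorem \ref{result:swap}.
The diagonal is the fixed point set of the isometry $\sigma$, so it is a totally geodesic $2$-sphere.
The manifold is simply connected and has $b_2=2$.
\end{proof}

\end{document}
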